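\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{A characterization of groups having a stable action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A20, 22D10, 22D55, 43A07}
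\keywords{Inner amenability, orbit equivalence, stability, property (T)}

\begin{abstract}
We characterize, in terms of unitary representations, the countable groups having an ergodic, free, probability-measure-preserving and stable action, and show that a generic action of any such group is stable.
This settles a problem going back to Jones-Schmidt in 1987.
It follows that an inner amenable group has a stable action if it has the Haagerup property, or if it is finitely generated and simple.
\end{abstract}

\maketitle


\section{Introduction}

All acting groups in this paper are countable and discrete, and ``p.m.p.'' abbreviates ``probability-measure-preserving''.
An ergodic, free and p.m.p.\ action is called {\it stable} if its orbit equivalence relation $\calr$ is isomorphic to $\calr \times \calr_0$, where $\calr_0$ is the ergodic hyperfinite equivalence relation of type ${\rm II}_1$.
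A group having such an action is also called {\it stable}.
A group is called {\it inner amenable} if it carries a conjugation-invariant mean which is {\it diffuse}, that is, vanishes on finite sets (\cite{effros}).

The problem of deciding which groups are stable originates in the work of Jones-Schmidt \cite{js}.
They proved that stable groups are inner amenable, and asked in \cite[Problem 4.2]{js} whether this condition is sufficient.
Kida \cite{kida-inn} showed that it is not, even for groups whose non-trivial conjugacy classes are all infinite.
His examples are HNN extensions of a group with property (T) having a central element of infinite order.
Since then, many groups have been shown to be stable (\cite{kida-stab}, \cite{td}, \cite{kerr-td}), and two characterizations have been found for special classes.
Kida \cite{kida-srt}, \cite{kida-sce} proved that a group $\Gamma$ with a central subgroup $C$ is stable if and only if either the pair $(\Gamma, C)$ does not have property (T) or $\Gamma /C$ is stable.
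Tucker-Drob \cite[Theorem 16]{td} proved that a linear group is stable if and only if it does not have property (T) relative to its inner radical, which is a certain amenable normal subgroup.
His result extends to groups with the minimal condition on centralizers.

Both characterizations depend on an amenable normal subgroup, and a general stable group has no non-trivial one.
Our main result applies to every countable group.

\begin{thm}\label{thm-main}
For a countable group $\Gamma$, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] The group $\Gamma$ has an ergodic, free, p.m.p.\ and stable action.
\item[(ii)] A generic p.m.p.\ action of $\Gamma$ on an atomless standard probability space is free, weakly mixing and stable.
\item[(iii)] There exist countably many subgroups $H_i$ of $\Gamma$ and unitary representations $\sigma_i$ of $H_i$ such that $\sigma_i$ has no non-zero vector fixed by the center of $H_i$, and the representation $\bigoplus_i\Ind_{H_i}^{\Gamma}\sigma_i$ has almost invariant vectors.
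\end{enumerate}
\end{thm}

\begin{rem}
Suppose that every non-trivial conjugacy class of $\Gamma$ is infinite.
Then $\Gamma$ is inner amenable if and only if $\bigoplus_i\Ind_{H_i}^{\Gamma}1$ has almost invariant vectors for some subgroups $H_i$ with non-trivial center.
Stability thus differs from inner amenability exactly in that the centers are required to act without fixed vectors.
\end{rem}

Condition (iii) involves no action on a measure space, and can be tested on large classes of groups.
We first use it to answer the question of Jones-Schmidt affirmatively for three such classes.

\begin{thm}\label{thm-ia}
An inner amenable group $\Gamma$ is stable in each of the following cases:
\begin{enumerate}
\item[(i)] The group $\Gamma$ has the Haagerup property.
\item[(ii)] The group $\Gamma$ is finitely generated, and each of its infinite normal subgroups is of finite index. This includes finitely generated simple groups.
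\item[(iii)] The group $\Gamma$ has no infinite abelian torsion subgroup, and has no element $a$ of infinite order such that the pair $(C_{\Gamma}(a), \langle a\rangle)$ has property (T), where $C_{\Gamma}(a)$ is the centralizer of $a$.
\end{enumerate}
\end{thm}

Case (i) was known when $\Gamma$ has infinite center (\cite[Theorem 1.1]{kida-srt}), and more generally when $\Gamma$ is an extension of an amenable group by a normal subgroup having an injective asymptotically central sequence (\cite[Theorem 18]{td}).
Case (iii) shows that the use of property (T) in \cite{kida-inn} cannot be avoided among torsion-free groups:
every torsion-free inner amenable group with no stable action contains a subgroup $E$ with a central element $a$ of infinite order such that $(E, \langle a\rangle)$ has property (T).

We next obtain permanence properties.

\begin{thm}\label{thm-perm}
The following assertions hold:
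\begin{enumerate}
\item[(i)] If a group $\Gamma$ acts on a countable set with an invariant mean and the stabilizer of every point is stable, then $\Gamma$ is stable.
In particular, a group with a stable co-amenable subgroup is stable, and so is an increasing union of stable groups.
\item[(ii)] A direct product $\Gamma_1\times \Gamma_2$ is stable if and only if $\Gamma_1$ or $\Gamma_2$ is stable.
\item[(iii)] Let $N$ be a normal subgroup of $\Gamma$ carrying a mean invariant under left translation by $N$ and conjugation by $\Gamma$.
Then $\Gamma$ is stable if and only if either the pair $(\Gamma, N)$ does not have property (T) or $\Gamma /N$ is stable.
\end{enumerate}
\end{thm}

The closest precedents of assertion (i) are \cite[Theorem 17]{td} and \cite[Theorem 4.4]{kerr-td}, where a suitable action of the whole group is assumed to be given, and the invariance of stability under virtual isomorphism (\cite{ktd}).
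Marrakchi \cite{mar} proved the analogue of assertion (ii) for equivalence relations, which covers product actions of $\Gamma_1\times \Gamma_2$.
Assertion (iii) answers the question raised in \cite[Remark 1.4]{kida-sce}.
It contains Kida's characterization above, and, combined with the structure theorem \cite[Theorem 13]{td}, that of Tucker-Drob.
We also get a sharp form of the non-stability theorem in \cite{kida-inn}.

\begin{cor}\label{cor-hnn}
Let $a$ be a central element of infinite order in a group $E$, and let $p, q\in \Z \setminus \{ 0\}$.
Then the group $\langle \, E,\ t\mid ta^pt^{-1}=a^q\, \rangle$ is stable if and only if the pair $(E, \langle a\rangle)$ does not have property (T).
\end{cor}

Let us outline how condition (iii) of Theorem \ref{thm-main} produces a stable action.
By the criterion of Jones-Schmidt, we need elements of the full group which almost commute with $\Gamma$, move an almost invariant set, and almost preserve any given measurable set.
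In general these cannot be taken to be elements of $\Gamma$.
We obtain involutions with the first two properties on a Poisson suspension, by letting an isolated point of a random configuration decide which element of $\Gamma$ is applied to the configuration.
We then show that a small perturbation of any given action has involutions with all three properties, and apply the Baire category theorem.

Section \ref{sec-ter} collects terminology and the known results we use.
Theorems \ref{thm-main} and \ref{thm-ia} are proved in Sections \ref{sec-main} and \ref{sec-ia}, respectively.
Section \ref{sec-perm} contains the proofs of Theorem \ref{thm-perm} and Corollary \ref{cor-hnn}.


\section{Terminology}\label{sec-ter}

Null sets are ignored throughout, Hilbert spaces are separable, and $e$ denotes the neutral element of a group.

\medskip

\noindent {\bf Stable actions.}
For a free p.m.p.\ action $\Gamma \acts (X, \mu)$ with orbit equivalence relation $\calr$, the {\it full group} $[\calr]$ consists of the automorphisms $T$ of $(X, \mu)$ with $Tx\in \Gamma x$ for a.e.\ $x$.
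A sequence $(A_n)$ of Borel subsets of $X$ is {\it asymptotically invariant} if $\mu(\gamma A_n\sd A_n)\to 0$ for any $\gamma \in \Gamma$.
We use the following criterion (\cite[Remark 3.3 and Theorem 3.4]{js}; see also \cite[Theorem 2.1 and Lemma 2.3]{kida-sce}).

\begin{thm}[Jones-Schmidt]\label{thm-js}
An ergodic, free and p.m.p.\ action $\Gamma \acts (X, \mu)$ is stable if and only if there exist a sequence $(T_n)$ in $[\calr]$ and an asymptotically invariant sequence $(A_n)$ such that
\begin{enumerate}
\item[(1)] $\mu(\{ \, x\in X\mid T_n\gamma x\neq \gamma T_nx\, \})\to 0$ for any $\gamma \in \Gamma$;
\item[(2)] $\liminf_n\mu(T_nA_n\sd A_n)>0$; and
\item[(3)] $\mu(T_nP\sd P)\to 0$ for any Borel subset $P$ of $X$.
\end{enumerate}
\end{thm}

\noindent {\bf The space of actions.}
Let $(X, \mu)$ be an atomless standard probability space.
The set $A(\Gamma, X, \mu)$ of p.m.p.\ actions of $\Gamma$ on $(X, \mu)$ is a Polish space, in which an action $\alpha$ has a neighborhood basis consisting of the sets
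\begin{equation}\label{eq-nbd}
\{ \, \beta \mid \mu(\beta(s)P\sd \alpha(s)P)<\ve \ \textrm{for any}\ s\in F\ \textrm{and}\ P\in \calp \, \},
\end{equation}
where $F\subset \Gamma$ is finite, $\calp$ is a finite family of Borel sets and $\ve >0$.
A property is {\it generic} if it holds on a dense $G_{\delta}$ set.
Freeness is generic (\cite{gk}).
If $\Gamma$ does not have property (T), then ergodicity is generic (\cite{gw}), and so is weak mixing (\cite{kp}).
These facts are also found in \cite[Sections 10 and 12]{kec}.

\medskip

\noindent {\bf Representations.}
For a unitary representation $(\pi, \calh)$ of $\Gamma$, a non-empty finite subset $F$ of $\Gamma$ and $\eta \in \calh$, we set
\[|\eta |_F=\max_{s\in F}\Vert \pi(s)\eta -\eta \Vert.\]
We say that $\pi$ has {\it almost invariant vectors} if for any $F$, there are unit vectors $\eta$ with $|\eta|_F$ arbitrarily small.
For a subgroup $\Lambda$, the pair $(\Gamma, \Lambda)$ has {\it property (T)} if every representation of $\Gamma$ with almost invariant vectors has a non-zero $\Lambda$-invariant vector.
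The group $\Gamma$ has the {\it Haagerup property} if it has a representation with almost invariant vectors whose matrix coefficients vanish at infinity.
By continuity of induction (\cite[Theorem F.3.5]{bhv}), we have the following.

\begin{lem}\label{lem-ind}
Let $\Lambda_j$ be subgroups of $\Gamma$ and let $\pi_j$ be representations of $\Lambda_j$.
If each $\pi_j$ has almost invariant vectors and so does $\bigoplus_j\ell^2(\Gamma /\Lambda_j)$, then $\bigoplus_j\Ind_{\Lambda_j}^{\Gamma}\pi_j$ has almost invariant vectors.
\end{lem}

\noindent {\bf Means.}
A {\it mean} on a set is a finitely additive probability measure defined on all its subsets.
If $m$ is an invariant mean on a countable $\Gamma$-set $D$, then by Day's convexity argument, $m$ is the weak${}^*$ limit of a net $(f_i)$ of non-negative unit vectors in $\ell^1(D)$ with $\Vert \gamma f_i-f_i\Vert_1\to 0$ for any $\gamma \in \Gamma$.
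We call $(f_i)$ an {\it approximating net} for $m$.
The unit vectors $f_i^{1/2}\in \ell^2(D)$ then satisfy $|f_i^{1/2}|_F\to 0$ for any $F$.
We denote by $\Ad$ the representation of $\Gamma$ on $\ell^2(\Gamma)$ defined by $\Ad(\gamma)\delta_c=\delta_{\gamma c\gamma^{-1}}$.


\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

The implication (ii) $\Rightarrow$ (i) is obvious.
After reformulating condition (iii), we prove (i) $\Rightarrow$ (iii) and (iii) $\Rightarrow$ (ii).

\medskip

\noindent {\bf Graded representations.}
By a {\it graded representation} of $\Gamma$ we mean a unitary representation $(\pi, \calh)$ together with an orthogonal decomposition $\calh =\bigoplus_{c\in \Gamma}\calh_c$ such that
\[\pi(\gamma)\calh_c=\calh_{\gamma c\gamma^{-1}}\quad \textrm{for any}\ \gamma, c\in \Gamma.\]
We write $\eta_c$ for the component of $\eta \in \calh$ in $\calh_c$.
The {\it twist} is the unitary operator $\theta$ on $\calh$ which acts on $\calh_c$ as $\pi(c)$.
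It preserves each $\calh_c$.
It also commutes with $\pi(\Gamma)$, because for $\xi \in \calh_c$, we have
\[\theta \pi(\gamma)\xi =\pi(\gamma c\gamma^{-1})\pi(\gamma)\xi =\pi(\gamma)\theta \xi.\]
These notions are classical: graded representations are the unitary modules over the quantum double of $\Gamma$, and $\theta$ is given by its ribbon element (see \cite{dpr} for finite groups).
For any representation $(\sigma, \calk)$, the representation $\Ad \otimes \sigma$ on $\ell^2(\Gamma)\otimes \calk$ is graded by the subspaces $\delta_c\otimes \calk$, and its twist sends $\delta_c\otimes \xi$ to $\delta_c\otimes \sigma(c)\xi$.

\begin{prop}\label{prop-gr}
The following conditions are equivalent:
\begin{enumerate}
\item[(a)] Condition (iii) of Theorem \ref{thm-main} holds.
\item[(b)] There exists a graded representation of $\Gamma$ with almost invariant vectors whose twist has no non-zero fixed vector.
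\item[(c)] For any finite $F\subset \Gamma$ and any $\ve >0$, there exist a graded representation of $\Gamma$ and a unit vector $\eta$ in it with $|\eta |_F<\ve$ and $\Vert \theta \eta -\eta \Vert \geq 1$.
\item[(d)] There is no pair of a finite set $F\subset \Gamma$ and a number $K>0$ such that
\begin{equation}\label{eq-gap}
\Vert \theta \eta -\eta \Vert \leq K|\eta |_F
\end{equation}
for every vector $\eta$ in every graded representation of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) $\Rightarrow$ (b).
Let $H$ be a subgroup with center $\{ z_1, z_2,\ldots \}$, and let $(\sigma, \calk)$ be a representation of $H$ in which the center fixes no non-zero vector.
Let $\calk_j$ be the orthogonal complement of the vectors fixed by $z_1,\ldots, z_j$ in the space of vectors fixed by $z_1,\ldots, z_{j-1}$.
Then $\calk =\bigoplus_j\calk_j$, each $\calk_j$ is $H$-invariant, and $z_j$ fixes no non-zero vector of $\calk_j$.
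The space of $\Ind_H^{\Gamma}\sigma$ is the direct sum of the translates $\gamma \calk_j$ over all $j$ and $\gamma H\in \Gamma /H$.
We give $\gamma \calk_j$ the degree $\gamma z_j\gamma^{-1}$, which depends only on $j$ and $\gamma H$.
This is a grading.
Its twist acts on $\gamma \calk_j$ as a conjugate of $\sigma(z_j)|_{\calk_j}$, and thus has no non-zero fixed vector.
Apply this to each $(H_i, \sigma_i)$ and take the direct sum.

(b) $\Rightarrow$ (a).
A graded representation is the direct sum of the representations $\Ind_{C_{\Gamma}(c)}^{\Gamma}\calh_c$, where $c$ runs through representatives of the conjugacy classes.
The element $c$ is central in $C_{\Gamma}(c)$ and acts on $\calh_c$ as $\theta$.

(b) $\Rightarrow$ (c).
Pick a unit vector $\eta$ with $|\eta|_F<\ve$ in the representation given by (b).
By the mean ergodic theorem, $n^{-1}\sum_{k=1}^n\theta^k\eta \to 0$.
Hence there is $k\geq 1$ with ${\rm Re}\langle \theta^k\eta, \eta \rangle \leq 1/2$, that is, $\Vert \theta^k\eta -\eta \Vert \geq 1$.
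The subspaces $\calh'_d=\bigoplus_{c^k=d}\calh_c$ form another grading of the same representation, and its twist is $\theta^k$.

(c) $\Rightarrow$ (d) is clear.

(d) $\Rightarrow$ (b).
Let $(F_n)$ be an increasing sequence of finite sets with union $\Gamma$.
Choose a vector $\eta_n$ in a graded representation with $\Vert \theta \eta_n-\eta_n\Vert >n|\eta_n|_{F_n}$, and set $\xi_n=\theta \eta_n-\eta_n$.
As $\theta$ commutes with $\Gamma$, we have $|\xi_n|_{F_n}\leq 2|\eta_n|_{F_n}<2\Vert \xi_n\Vert /n$.
The vector $\xi_n$ lies in the orthogonal complement of the $\theta$-fixed vectors, which is a graded subrepresentation.
The direct sum of these subrepresentations over $n$ satisfies (b).
\end{proof}

\begin{lem}
If $\Gamma$ is stable, then condition (iii) of Theorem \ref{thm-main} holds.
\end{lem}

\begin{proof}
Let $\Gamma \acts (X, \mu)$, $(T_n)$ and $(A_n)$ be as in Theorem \ref{thm-js}, and set $D_n=A_n\setminus T_n^{-1}A_n$.
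We have $T_nD_n\cap D_n=\emptyset$.
By conditions (1) and (2) in that theorem, $(D_n)$ is asymptotically invariant and $\liminf_n\mu(D_n)>0$.
The sets $D_{n, c}=\{ \, x\in D_n\mid T_nx=cx\, \}$ with $c\in \Gamma$ partition $D_n$.
Let $\pi$ be the graded representation on $\ell^2(\Gamma)\otimes L^2(X, \mu)$, and set
\[\eta_n=\sum_{c\in \Gamma}\delta_c\otimes 1_{D_{n, c}}.\]
Then $\Vert \eta_n\Vert^2=\mu(D_n)$.
For $s\in \Gamma$, we have
\[\langle \pi(s)\eta_n, \eta_n\rangle =\mu(\{ \, x\in D_n\mid sx\in D_n,\ T_nsx=sT_nx\, \}),\]
and therefore $\Vert \pi(s)\eta_n-\eta_n\Vert \to 0$.
Since $cD_{n, c}\subset T_nD_n$ is disjoint from $D_{n, c}$, the vectors $\theta \eta_n$ and $\eta_n$ are orthogonal.
Thus $\Vert \theta \eta_n-\eta_n\Vert^2=2\mu(D_n)$, and condition (d) of Proposition \ref{prop-gr} holds.
\end{proof}

In the rest of this section, we assume the conditions in Proposition \ref{prop-gr}.

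\medskip

\noindent {\bf An action on an infinite measure space.}
We first turn vectors into sets.
For this we use Gaussian actions, as Connes-Weiss \cite{cw} and Robertson-Steger \cite{rs} did in their characterizations of property (T), and as Kida \cite{kida-srt} did for central extensions.

\begin{lem}\label{lem-inf}
For any finite $F\subset \Gamma$ and any $\ve >0$, there exist a measure-preserving action of $\Gamma$ on an atomless standard $\sigma$-finite measure space $(\Omega, \lambda)$, a Borel partition $\Omega =\bigsqcup_{c\in \Gamma}\Omega_c$ with $\gamma \Omega_c=\Omega_{\gamma c\gamma^{-1}}$ for any $\gamma, c\in \Gamma$, and a Borel subset $M$ of $\Omega$ such that
\[1/4\leq \lambda(M)\leq 1,\quad \Theta M\cap M=\emptyset \quad \textrm{and}\quad \lambda(sM\sd M)<\ve \ \textrm{for any}\ s\in F.\]
Here $\Theta$ is the automorphism of $\Omega$ acting on $\Omega_c$ as $c$, which preserves $\lambda$ and commutes with $\Gamma$.
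\end{lem}

\begin{proof}
Choose a graded representation $(\pi, \calh)$ and a unit vector $\eta$ with $|\eta|_F<\ve /4$ and $\Vert \theta \eta -\eta \Vert \geq 1$.
Regard $\calh$ as a real Hilbert space, and let $\Gamma \acts (Z, \zeta)$ be the associated Gaussian action (\cite[Section A.7]{bhv}).
It comes with a real-linear $\Gamma$-equivariant isometry $\xi \mapsto \hat{\xi}$ from $\calh$ into the space of real-valued functions in $L^2(Z, \zeta)$.
We set $\Omega =\Gamma \times Z\times \R$ and $\Omega_c=\{ c\} \times Z\times \R$.
Let $\lambda$ be the product of the counting measure, $\zeta$ and the measure $2|t|\, dt$, and let $\Gamma$ act by $\gamma (c, z, t)=(\gamma c\gamma^{-1}, \gamma z, t)$.

For $\xi \in \calh$, let $D(\xi)$ be the set of points $(c, z, t)$ such that $t$ lies between $0$ and $\widehat{\xi_c}(z)$.
Then
\[\lambda(D(\xi))=\Vert \xi \Vert^2,\quad \gamma D(\xi)=D(\pi(\gamma)\xi)\quad \textrm{and}\quad \Theta D(\xi)=D(\theta \xi).\]
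For real numbers $a\leq b$, we have
\[\frac{(b-a)^2}{2}\leq \int_a^b2|t|\, dt\leq (b-a)(|a|+|b|).\]
Integrating this and using the Cauchy-Schwarz inequality, we obtain
\[\frac{1}{2}\Vert \xi -\xi'\Vert^2\leq \lambda(D(\xi)\sd D(\xi'))\leq 2\Vert \xi -\xi'\Vert \]
for any unit vectors $\xi$, $\xi'$.
Set $D=D(\eta)$ and $M=D\setminus \Theta D$.
Then $1\geq \lambda(M)=\lambda(D\sd \Theta D)/2\geq 1/4$.
The set $\Theta M$ is contained in $\Theta D$, and is hence disjoint from $M$.
Since $\Theta$ commutes with $\Gamma$, for $s\in F$ we have $\lambda(sM\sd M)\leq 2\lambda(sD\sd D)\leq 4|\eta|_F<\ve$.
\end{proof}

\noindent {\bf The Poisson suspension.}
The next proposition gives an involution in a full group which almost commutes with $F$ and moves an almost invariant set off itself.

\begin{prop}\label{prop-poi}
For any finite $F\subset \Gamma$ and any $\ve >0$, there exist a p.m.p.\ action $\Gamma \acts (Y, \nu)$ and Borel subsets $A_c$ of $Y$ indexed by $c\in \Gamma$ such that
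\begin{enumerate}
\item[(1)] the sets $A_c$ and $cA_c$ with $c\in \Gamma$ are all mutually disjoint;
\item[(2)] $\sum_c\nu(A_c)>1/100$; and
\item[(3)] $\sum_c\nu(sA_c\sd A_{scs^{-1}})<\ve$ for any $s\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-inf} to $F$ and $\ve /9$.
Let $(Y, \nu)$ be the Poisson point process on $\Omega$ with intensity $\lambda$ (\cite[Chapter 2]{king}).
A point $y\in Y$ is a counting measure on $\Omega$.
For a Borel set $V$ of finite measure, $y(V)$ has the Poisson distribution with mean $\lambda(V)$, and these random variables are independent for disjoint sets.
The formula $(\gamma y)(V)=y(\gamma^{-1}V)$ defines a p.m.p.\ action of $\Gamma$.

For Borel sets $U\subset V$ of finite measure, we set
\[[U, V]=\{ \, y\in Y\mid y(U)=y(V)=1\, \}.\]
Its measure is $\lambda(U)\exp(-\lambda(V))$.
Let $U'\subset V'$ be another such pair.
If $y\in [U, V]\setminus [U', V']$, then either $y(U\setminus U')\geq 1$, or both $y(U)\geq 1$ and $y(V'\setminus V)\geq 1$.
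The last two events are independent.
The measure of $[U, V]\setminus [U', V']$ is thus at most $\lambda(U\setminus U')+\lambda(U)\lambda(V'\setminus V)$, and
\begin{equation}\label{eq-poi}
\nu([U, V]\sd [U', V'])\leq \lambda(U\sd U')+(\lambda(U)+\lambda(U'))\lambda(V\sd V').
\end{equation}

We define
\[M_c=M\cap \Omega_c,\quad W=M\sqcup \Theta M,\quad W_c=W\cup c^{-1}W\quad \textrm{and}\quad A_c=[M_c, W_c].\]
Since $\Theta M_c=cM_c$, the sets $M_c$ and $cM_c$ with $c\in \Gamma$ form a partition of $W$.
The inclusions $M_c\subset W\subset W_c$ and $cM_c\subset W\subset cW_c$ show that
\[A_c\subset [M_c, W]\quad \textrm{and}\quad cA_c=[cM_c, cW_c]\subset [cM_c, W].\]
A configuration with exactly one point in $W$ has that point in only one member of the partition.
This proves (1).

We have $\lambda(W_c)\leq 4\lambda(M)$, and the function $t\exp(-4t)$ is decreasing on $[1/4, 1]$.
Hence
\[\sum_c\nu(A_c)\geq \lambda(M)\exp(-4\lambda(M))\geq \exp(-4)>1/100.\]

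Finally, fix $s\in F$ and set $r=\lambda(sM\sd M)$.
For $c\in \Gamma$, write $d=scs^{-1}$.
We have $sM_c=sM\cap \Omega_d$, and thus $\sum_c\lambda(sM_c\sd M_d)=r$.
We also have $sW_c=sW\cup d^{-1}sW$, and thus
\[\lambda(sW_c\sd W_d)\leq 2\lambda(sW\sd W)\leq 4r.\]
Apply inequality (\ref{eq-poi}) to $sA_c=[sM_c, sW_c]$ and $A_d$, and sum over $c$.
The sum in (3) is then at most $r+2\lambda(M)\cdot 4r\leq 9r<\ve$.
\end{proof}

\noindent {\bf Generic actions.}
Proposition \ref{prop-poi} says nothing about condition (3) of Theorem \ref{thm-js}, which we now arrange.
Fix an atomless standard probability space $(X, \mu)$.
Let $F\subset \Gamma$ be finite, let $\calp$ be a finite family of Borel subsets of $X$, and let $\ve >0$.
We define $\calu(F, \calp, \ve)$ as the set of $\alpha \in A(\Gamma, X, \mu)$ for which there exists a Borel set $A=\bigsqcup_{c\in \Gamma}A_c\subset X$, partitioned into Borel sets, such that
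\begin{enumerate}
\item[(U1)] $\mu(A)>1/100$;
\item[(U2)] $\mu\bigl( \bigl( \bigcup_c\alpha(c)A_c\bigr) \setminus A\bigr)>\mu(A)-\ve$;
\item[(U3)] $\sum_c\mu(\alpha(s)A_c\sd A_{scs^{-1}})<\ve$ for any $s\in F$; and
\item[(U4)] $\sum_c\mu(A_c\cap (\alpha(c)^{-1}P\sd P))<\ve$ for any $P\in \calp$.
\end{enumerate}

\begin{lem}\label{lem-dense}
The set $\calu(F, \calp, \ve)$ is open and dense in $A(\Gamma, X, \mu)$.
\end{lem}

\begin{proof}
Fix the sets $A_c$.
If $c$ is restricted to a finite subset of $\Gamma$, then the left hand sides of (U2)--(U4) are continuous in $\alpha$.
Since $\sum_c\mu(A_c)\leq 1$, these truncations converge uniformly in $\alpha$.
This proves openness.

To prove density, pick $\alpha \in A(\Gamma, X, \mu)$ and a neighborhood of it.
The set $\calu(F, \calp, \ve)$ shrinks when $F$ and $\calp$ are enlarged and $\ve$ is decreased.
We may therefore assume that the neighborhood is the set (\ref{eq-nbd}), with the same $F$, $\calp$ and $\ve$.
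Let $\Gamma \acts (Y, \nu)$ and $(A_c)$ be given by Proposition \ref{prop-poi}, and set $B_c=cA_c$.
Define $u\colon Y\to \Gamma$ by $u=c$ on $B_c$ and $u=e$ outside $\bigcup_cB_c$.
The formula
\[\beta(\gamma)(y, x)=\bigl( \gamma y,\ \alpha(u(\gamma y)^{-1}\gamma u(y))x\bigr)\]
defines a p.m.p.\ action $\beta$ of $\Gamma$ on $(Y\times X, \nu \times \mu)$.
If $y\in A_c$, then $u(y)=e$ and $u(cy)=c$, so that
\begin{equation}\label{eq-fix}
\beta(c)(y, x)=(cy, x)\quad \textrm{for}\ y\in A_c.
\end{equation}
For $s\in F$, set $N_s=\bigcup_c(B_c\sd s^{-1}B_{scs^{-1}})$.
With $d=scs^{-1}$, we have
\begin{equation}\label{eq-b}
sB_c\sd B_d=d(sA_c\sd A_d),
\end{equation}
and hence $\nu(N_s)<\ve$.
If $y\not\in N_s$, then $u(sy)=su(y)s^{-1}$, so that
\begin{equation}\label{eq-close}
\beta(s)(y, x)=(sy, \alpha(s)x)\quad \textrm{for}\ y\not\in N_s.
\end{equation}

Let $\mathcal{Q}$ be the finite partition of $X$ generated by the sets $P$ and $\alpha(s)P$ with $P\in \calp$ and $s\in F$.
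Since $X$ is atomless, there is an isomorphism of probability spaces $\Psi \colon Y\times X\to X$ with $\Psi(Y\times Q)=Q$ for any $Q\in \mathcal{Q}$.
Set $\beta'(\gamma)=\Psi \beta(\gamma)\Psi^{-1}$.
For $s\in F$ and $P\in \calp$, equation (\ref{eq-close}) gives
\[\mu(\beta'(s)P\sd \alpha(s)P)=(\nu \times \mu)\bigl( (Y\times P)\sd \beta(s)^{-1}(Y\times \alpha(s)P)\bigr) \leq \nu(N_s)<\ve.\]
Thus $\beta'$ belongs to the given neighborhood.
For $\beta'$, the sets $\Psi(A_c\times X)$ satisfy (U1)--(U3) by Proposition \ref{prop-poi}, and the sum in (U4) is zero by equation (\ref{eq-fix}).
\end{proof}

Choose finite sets $F_n$ increasing to $\Gamma$, and increasing finite families $\calp_n$ whose union is dense in the measure algebra of $(X, \mu)$.
By Lemma \ref{lem-dense}, the set $\calu =\bigcap_n\calu(F_n, \calp_n, 1/n)$ is a dense $G_{\delta}$ subset of $A(\Gamma, X, \mu)$.

\begin{lem}\label{lem-stable}
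Any ergodic and free action in $\calu$ is stable.
\end{lem}

\begin{proof}
We omit the symbol for the action.
Fix $n$, and let $A=\bigsqcup_cA_c$ satisfy (U1)--(U4) for $F_n$, $\calp_n$ and $1/n$.
Partition $(\bigcup_ccA_c)\setminus A$ into Borel sets $B'_c\subset cA_c$, and set $A'_c=c^{-1}B'_c$ and $A'=\bigsqcup_cA'_c$.
The sets $A'_c$ and $B'_c$ are all mutually disjoint.
By (U2), we have $\mu(A\setminus A')<1/n$.
It follows from (U3) that for $s\in F_n$,
\[\mu(sA'\sd A')\leq \sum_c\mu(sA'_c\sd A'_{scs^{-1}})<3/n.\]
As in equation (\ref{eq-b}), the last sum is unchanged if the sets $A'_c$ are replaced by the sets $B'_c$.

Let $T$ be the involution in the full group which is equal to $c$ on $A'_c$, to $c^{-1}$ on $B'_c$, and to the identity elsewhere.
Fix $s\in F_n$.
Any $x$ outside a set of measure less than $6/n$ has the following property:
for every $c$, we have $x\in A'_c$ if and only if $sx\in A'_{scs^{-1}}$, and $x\in B'_c$ if and only if $sx\in B'_{scs^{-1}}$.
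For such $x$, we have $Tsx=sTx$.
Moreover,
\[\mu(TA'\sd A')=2\mu(A')>1/50-2/n,\]
and for $P\in \calp_n$, condition (U4) gives
\[\mu(TP\sd P)=2\sum_c\mu(A'_c\cap (c^{-1}P\sd P))<2/n.\]
As $n$ varies, the maps $T$ and the sets $A'$ satisfy the conditions in Theorem \ref{thm-js}.
\end{proof}

If $\eta$ is a $\Gamma$-invariant vector in a graded representation, then $\pi(c)\eta_c=\eta_c$ for any $c$, and hence $\theta \eta =\eta$.
The representation in Proposition \ref{prop-gr} (b) therefore has no non-zero invariant vector, and $\Gamma$ does not have property (T).
Consequently, a generic action of $\Gamma$ is free, is weakly mixing and belongs to $\calu$.
It is stable by Lemma \ref{lem-stable}.
This establishes (iii) $\Rightarrow$ (ii), and with it Theorem \ref{thm-main}.


\section{Proof of Theorem \ref{thm-ia}}\label{sec-ia}

By Theorem \ref{thm-main} and Proposition \ref{prop-gr}, a group is not stable exactly when inequality (\ref{eq-gap}) holds for some $F$ and $K$.
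This imposes strong restrictions on conjugation-invariant means.

\begin{prop}\label{prop-mean}
Let $\Gamma$ be a group which is not stable, and let $F$ and $K$ satisfy inequality (\ref{eq-gap}).
Then for any conjugation-invariant mean $m$ on $\Gamma$, the following assertions hold:
\begin{enumerate}
\item[(1)] For any representation $\sigma$ of $\Gamma$ and any vector $v$ in it, we have
\[\int_{\Gamma}\Vert \sigma(c)v-v\Vert^2\, dm(c)\leq K^2|v|_F^2.\]
\item[(2)] The set of $c\in \Gamma$ such that $(C_{\Gamma}(c), \langle c\rangle)$ has property (T) is of $m$-measure one.
\item[(3)] There exists a normal subgroup $N$ of $\Gamma$ with $m(N)=1$ such that for any finite subset $S$ of $N$, its centralizer $C_N(S)$ in $N$ has a left coset of positive $m$-measure.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(f_i)$ be an approximating net for $m$.
In the graded representation $\Ad \otimes \sigma$, the vectors $\eta_i=f_i^{1/2}\otimes v$ satisfy
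\[\Vert \theta \eta_i-\eta_i\Vert^2=\sum_cf_i(c)\Vert \sigma(c)v-v\Vert^2\quad \textrm{and}\quad |\eta_i|_F\to |v|_F.\]
Assertion (1) thus follows from inequality (\ref{eq-gap}).

Let $D$ be the complement of the set in (2), and let $c_1, c_2,\ldots$ represent the conjugacy classes in $D$.
Each $C_{\Gamma}(c_j)$ has a representation $\sigma_j$ with almost invariant vectors in which its central element $c_j$ fixes no non-zero vector.
If $m(D)>0$, then $\ell^2(D)=\bigoplus_j\ell^2(\Gamma /C_{\Gamma}(c_j))$ has almost invariant vectors.
By Lemma \ref{lem-ind}, condition (iii) of Theorem \ref{thm-main} holds, contrary to our assumption.
This proves (2).

Let $N$ be the set of $h\in \Gamma$ for which there is a finite set $R\subset \Gamma$ with
\[m(\{ \, c\in \Gamma \mid chc^{-1}\in R\, \})=1.\]
This is a subgroup, and it is normal because $m$ is conjugation-invariant.
For a finite subset $S$ of $N$, finitely many left cosets of $C_{\Gamma}(S)$ cover a set of measure one.
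The intersection of such a coset with $N$ is either empty or a left coset of $C_N(S)$.
It therefore remains to show that $m(N)=1$.

Define a contraction $Q$ on $\ell^2(\Gamma)$ by $\langle Qv, v'\rangle =\int \langle \Ad(c)v, v'\rangle \, dm(c)$.
Its power $Q^k$ is given by the same formula, with $m$ replaced by the conjugation-invariant mean
\[A\mapsto \int \cdots \int 1_A(c_1\cdots c_k)\, dm(c_k)\cdots dm(c_1).\]
Fix $v\in \ell^2(\Gamma)$.
Applying (1) to this mean, we get $\Vert Q^kv-v\Vert \leq K|v|_F$ for any $k\geq 1$.
The mean ergodic theorem then provides $w\in \ell^2(\Gamma)$ with $Qw=w$ and $\Vert w-v\Vert \leq K|v|_F$.
We have
\[\int \Vert \Ad(c)w-w\Vert^2\, dm(c)=2\Vert w\Vert^2-2\, {\rm Re}\langle Qw, w\rangle =0.\]
Suppose that $w(h)\neq 0$.
The set $R=\{ \, g\in \Gamma \mid |w(g)|>|w(h)|/2\, \}$ is finite, and $\Vert \Ad(c)w-w\Vert \geq |w(h)|/2$ whenever $chc^{-1}\not\in R$.
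It follows that $h\in N$.
The vector $w$ is thus supported on $N$, and $\sum_{h\not\in N}|v(h)|^2\leq K^2|v|_F^2$.
Taking $v=f_i^{1/2}$ and passing to the limit, we obtain $m(\Gamma \setminus N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ia}]
Let $m$ be a diffuse conjugation-invariant mean on $\Gamma$.
We suppose that $\Gamma$ is not stable, take $F$, $K$ and $N$ as in Proposition \ref{prop-mean}, and derive a contradiction in each case.

(i) Let $\sigma$ be a representation with almost invariant vectors whose coefficients vanish at infinity.
Since $m$ is diffuse, the integral in Proposition \ref{prop-mean} (1) is equal to $2$ for any unit vector $v$.
This is impossible when $|v|_F<1/K$.

(ii) The subgroup $N$ is infinite because $m(N)=1$.
It is hence of finite index, and has a finite generating set $S$.
The center $C_N(S)$ of $N$ has a coset of positive measure, and is therefore an infinite normal subgroup of $\Gamma$.
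It follows that $\Gamma$ is virtually abelian, and we are in case (i).

(iii) We define a diffuse conjugation-invariant mean $m'$ on $\Gamma$ by $m'(A)=\int m(cA)\, dm(c)$.
By our hypothesis and Proposition \ref{prop-mean} (2), the set of torsion elements has $m'$-measure one.
Let $S$ be a finite subset of $N$, and choose $g$ with $m(gC_N(S))>0$.
Then $m'(C_N(S))\geq m(gC_N(S))^2>0$, and $C_N(S)$ contains infinitely many torsion elements.
We can thus inductively choose infinitely many distinct and mutually commuting torsion elements in $N$.
They generate an infinite abelian torsion subgroup, which was excluded.
\end{proof}

\begin{rem}
We do not know whether every inner amenable group with no stable action has an infinite subgroup relative to which it has property (T).
By Theorem \ref{thm-ia} (iii), this holds unless the group contains an infinite abelian torsion subgroup.
Proposition \ref{prop-mean} (1) is a form of relative property (T) which is valid with no restriction on torsion.
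\end{rem}


\section{Proof of Theorem \ref{thm-perm} and Corollary \ref{cor-hnn}}\label{sec-perm}

In this section, (b), (c) and (d) refer to the conditions in Proposition \ref{prop-gr}.
Each of them is now known to be equivalent to stability.

\medskip

\noindent {\bf Amenable actions with stable stabilizers.}
We prove Theorem \ref{thm-perm} (i).
Write the given set as $\bigsqcup_j\Gamma /\Lambda_j$.
Let $\pi_j$ be a representation of $\Lambda_j$ as in Theorem \ref{thm-main} (iii).
By Lemma \ref{lem-ind}, the representation $\bigoplus_j\Ind_{\Lambda_j}^{\Gamma}\pi_j$ has almost invariant vectors.
By induction in stages, it is again of the form in Theorem \ref{thm-main} (iii).
Hence $\Gamma$ is stable.
The two special cases follow by considering the set $\Gamma /\Lambda$ for a co-amenable subgroup $\Lambda$, and the set $\bigsqcup_n\Gamma /\Gamma_n$ for an increasing union $\Gamma =\bigcup_n\Gamma_n$.

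\medskip

\noindent {\bf Direct products.}
We prove Theorem \ref{thm-perm} (ii).
If the pairs $(H_i, \sigma_i)$ satisfy Theorem \ref{thm-main} (iii) for $\Gamma_1$, then the pairs $(H_i\times \Gamma_2, \sigma_i\otimes 1)$ satisfy it for $\Gamma_1\times \Gamma_2$.
The same argument applies to $\Gamma_2$.

Conversely, let $(\pi, \calh)$ be a graded representation of $\Gamma_1\times \Gamma_2$.
Its restriction to $\Gamma_1$ is graded by the subspaces $\bigoplus_{c_2}\calh_{(c_1, c_2)}$ with $c_1\in \Gamma_1$, and the corresponding twist $\theta_1$ acts on $\calh_{(c_1, c_2)}$ as $\pi(c_1, e)$.
Define $\theta_2$ similarly.
Then $\theta =\theta_1\theta_2$, and
\[\Vert \theta \eta -\eta \Vert \leq \Vert \theta_1\eta -\eta \Vert +\Vert \theta_2\eta -\eta \Vert \]
for any $\eta \in \calh$.
If (d) fails for both factors, it therefore fails for the product.

\medskip

\noindent {\bf Extensions.}
We prove Theorem \ref{thm-perm} (iii).
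Let $m$ be the given mean on $N$.
We set $\bar{\Gamma}=\Gamma /N$ and write $\bar{\gamma}$ for the coset $\gamma N$.

Suppose first that $(\Gamma, N)$ does not have property (T).
Take a representation $\sigma$ of $\Gamma$ with almost invariant vectors and no non-zero $N$-invariant vector.
For any unit vector $v$, the weak integral $\int \sigma(c)v\, dm(c)$ is $N$-invariant, and is thus zero.
It follows that $\int \Vert \sigma(c)v-v\Vert^2\, dm(c)=2$.
By Proposition \ref{prop-mean} (1), $\Gamma$ is stable.

Suppose next that $\bar{\Gamma}$ is stable.
Given a graded representation $(\pi, \calh)$ of $\bar{\Gamma}$ with twist $\theta$, we define a graded representation of $\Gamma$ by
\[\tilde{\calh}=\bigoplus_{c\in \Gamma}\delta_c\otimes \calh_{\bar{c}},\qquad \tilde{\pi}(\gamma)(\delta_c\otimes \xi)=\delta_{\gamma c\gamma^{-1}}\otimes \pi(\bar{\gamma})\xi,\]
and denote its twist by $\tilde{\theta}$.
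Choose a section $\tau \colon \bar{\Gamma}\to \Gamma$, and an approximating net $(f_i)$ for $m$ with respect to the action of $N\rtimes \Gamma$ on $N$.
Define isometries $V_i\colon \calh \to \tilde{\calh}$ by
\[V_i\xi =\sum_{h\in N}f_i(h)^{1/2}\, \delta_{\tau(b)h}\otimes \xi \quad \textrm{for}\ b\in \bar{\Gamma}\ \textrm{and}\ \xi \in \calh_b.\]
They satisfy $\tilde{\theta}V_i=V_i\theta$.
For $\gamma \in \Gamma$ and $b\in \bar{\Gamma}$, there is $k\in N$ such that
\[\gamma \tau(b)h\gamma^{-1}=\tau(\bar{\gamma}b\bar{\gamma}^{-1})\, k\gamma h\gamma^{-1}\quad \textrm{for any}\ h\in N.\]
The net $(f_i)$ is asymptotically invariant under the map $h\mapsto k\gamma h\gamma^{-1}$.
Hence $\Vert \tilde{\pi}(\gamma)V_i\xi -V_i\pi(\bar{\gamma})\xi \Vert \to 0$ for any $\xi \in \calh_b$, and therefore for any $\xi \in \calh$.
Condition (c) thus passes from $\bar{\Gamma}$ to $\Gamma$.

Suppose finally that $\Gamma$ is stable and $(\Gamma, N)$ has property (T).
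Let $(\pi, \calh)$ be as in (b), and let $\calh^N$ be the subspace of $N$-invariant vectors.
Its orthogonal complement is a subrepresentation, which does not have almost invariant vectors by property (T) of the pair.
The representation $\bar{\pi}$ of $\bar{\Gamma}$ on $\calh^N$ therefore has almost invariant vectors.
For $b\in \bar{\Gamma}$, the subspace $\calk_b=\bigoplus_{\bar{c}=b}\calh_c$ is $N$-invariant, so that $\calh^N$ is graded by the subspaces $\calh^N\cap \calk_b$.
If $\xi \in \calh^N\cap \calk_b$ and $\bar{c}=b$, then
\[(\bar{\pi}(b)\xi)_c=(\pi(c)\xi)_c=\pi(c)\xi_c=(\theta \xi)_c.\]
The twist of $\bar{\pi}$ is thus the restriction of $\theta$, and has no non-zero fixed vector.
Condition (b) holds for $\bar{\Gamma}$, and Theorem \ref{thm-perm} follows.

\medskip

\noindent {\bf HNN extensions.}
We turn to Corollary \ref{cor-hnn}, and denote by $\Gamma$ the group in its statement.

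Suppose that $(E, \langle a\rangle)$ has property (T).
Then $E$ is not amenable.
We claim that $m(\langle a\rangle)=1$ for any conjugation-invariant mean $m$ on $\Gamma$.
Let $o$ be the vertex of the Bass-Serre tree (\cite{serre}) with stabilizer $E$.
To $c\in \Gamma \setminus E$, assign the first edge of the geodesic from $o$ to $co$.
This map is equivariant for the conjugation action of $E$.
Since edge stabilizers are cyclic and $E$ is not amenable, there is no $E$-invariant mean on the set of edges.
It follows that $m(E)=1$.
The claim follows because $E\cap tEt^{-1}=\langle a^q\rangle$.

Let $(\eta_n)$ be a sequence of unit vectors in a graded representation $(\pi, \calh)$ of $\Gamma$ with $|\eta_n|_F\to 0$ for any finite $F$.
Any weak${}^*$ cluster point of the functions $c\mapsto \Vert (\eta_n)_c\Vert^2$ is a conjugation-invariant mean.
By the claim, the distance from $\eta_n$ to the $E$-invariant subspace $\bigoplus_{c\in \langle a\rangle}\calh_c$ tends to zero.
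By property (T) of the pair, this subspace contains a non-zero vector fixed by $a$.
Each of its components is fixed by $a$, and hence the vector is fixed by $\theta$.
Condition (b) fails, and $\Gamma$ is not stable.

Conversely, suppose that $(E, \langle a\rangle)$ does not have property (T).
Take a representation of $E$ with almost invariant vectors and no non-zero vector fixed by $a$, and disintegrate it over the spectrum of $a$.
We obtain representations $\sigma_l$ of $E$ and unit vectors $v_l$ for $l\in \N$ such that $\sigma_l(a)$ is a scalar $\omega_l\neq 1$ and $\Vert \sigma_l(g)v_l-v_l\Vert \to 0$ for any $g\in E$.
In particular, $\omega_l\to 1$.

Set $E_j=t^jEt^{-j}$ and $a_j=t^jat^{-j}$ for $j\in \Z$.
Fix $n\in \N$, and let $H_n$ be the subgroup generated by $E_{-n},\ldots, E_n$.
It is the amalgamated free product of these groups along the relations $a_{j+1}^p=a_j^q$.
The element $z=a_0^{p^nq^n}$ is equal to $a_j^{p^{n+j}q^{n-j}}$ whenever $|j|\leq n$, and is hence central in $H_n$.
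Set $k_j=p^{n-j}q^{n+j}$, and let $E_j\simeq E$ act on the $j$-th factor of
\[\bigotimes_{j=-n}^n\sigma_l^{\otimes k_j},\]
where a negative tensor power means a tensor power of the conjugate representation.
The element $a_j$ acts as the scalar $\omega_l^{k_j}$.
Since $pk_{j+1}=qk_j$, this defines a representation of $H_n$.
In it, $z$ acts as the scalar $\omega_l^{(pq)^{2n}}$, which is different from $1$ for all large $l$.
The direct sum over these $l$ has almost invariant vectors, namely tensor products of copies of $v_l$ and its conjugate.
By Theorem \ref{thm-main}, $H_n$ is stable.
The increasing union $\bigcup_nH_n$ is a normal subgroup of $\Gamma$ with quotient $\Z$.
Applying Theorem \ref{thm-perm} (i) twice, we conclude that $\Gamma$ is stable.
This proves Corollary \ref{cor-hnn}.


\begin{thebibliography}{99}

\bibitem{bhv}B. Bekka, P. de la Harpe and A. Valette, {\it Kazhdan's property (T)}, New Math. Monogr. 11, Cambridge Univ. Press, 2008.

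\bibitem{cw}A. Connes and B. Weiss, Property T and asymptotically invariant sequences, {\it Israel J. Math.} {\bf 37} (1980), 209--210.

\bibitem{dpr}R. Dijkgraaf, V. Pasquier and P. Roche, Quasi Hopf algebras, group cohomology and orbifold models, {\it Nuclear Phys. B Proc. Suppl.} {\bf 18B} (1990), 60--72.

\bibitem{effros}E. G. Effros, Property $\Gamma$ and inner amenability, {\it Proc. Amer. Math. Soc.} {\bf 47} (1975), 483--486.

\bibitem{gk}E. Glasner and J. L. King, A zero-one law for dynamical properties, in {\it Topological dynamics and applications}, Contemp. Math. 215, Amer. Math. Soc., 1998, 231--242.

\bibitem{gw}E. Glasner and B. Weiss, Kazhdan's property T and the geometry of the collection of invariant measures, {\it Geom. Funct. Anal.} {\bf 7} (1997), 917--935.

\bibitem{js}V. F. R. Jones and K. Schmidt, Asymptotically invariant sequences and approximate finiteness, {\it Amer. J. Math.} {\bf 109} (1987), 91--114.

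\bibitem{kec}A. S. Kechris, {\it Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{kp}D. Kerr and M. Pichot, Asymptotic Abelianness, weak mixing, and property T, {\it J. Reine Angew. Math.} {\bf 623} (2008), 213--235.

\bibitem{kerr-td}D. Kerr and R. Tucker-Drob, Dynamical alternating groups, stability, property Gamma, and inner amenability, arXiv:1902.04131.

\bibitem{kida-inn}Y. Kida, Inner amenable groups having no stable action, {\it Geom. Dedicata} {\bf 173} (2014), 185--192; arXiv:1211.0863.

\bibitem{kida-stab}Y. Kida, Stability in orbit equivalence for Baumslag-Solitar groups and Vaes groups, {\it Groups Geom. Dyn.} {\bf 9} (2015), 203--235.

\bibitem{kida-srt}Y. Kida, Stable actions of central extensions and relative property (T), {\it Israel J. Math.} {\bf 207} (2015), 925--959; arXiv:1309.3739.

\bibitem{kida-sce}Y. Kida, Stable actions and central extensions, {\it Math. Ann.} {\bf 369} (2017), 705--722; arXiv:1604.04756.

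\bibitem{ktd}Y. Kida and R. Tucker-Drob, Inner amenable groupoids and central sequences, {\it Forum Math. Sigma} {\bf 8} (2020), e29; arXiv:1810.11569.

\bibitem{king}J. F. C. Kingman, {\it Poisson processes}, Oxford Stud. Probab. 3, Oxford Univ. Press, 1993.

\bibitem{mar}A. Marrakchi, Stability of products of equivalence relations, {\it Compos. Math.} {\bf 154} (2018), 2005--2019.

\bibitem{rs}G. Robertson and T. Steger, Negative definite kernels and a dynamical characterization of property (T) for countable groups, {\it Ergodic Theory Dynam. Systems} {\bf 18} (1998), 247--253.

\bibitem{serre}J.-P. Serre, {\it Trees}, Springer Monogr. Math., Springer, 2003.

\bibitem{td}R. D. Tucker-Drob, Invariant means and the structure of inner amenable groups, {\it Duke Math. J.} {\bf 169} (2020), 2571--2628. Theorem numbers refer to arXiv:1407.7474.

\end{thebibliography}

\end{document}
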